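\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Gaussian contractions onto flat tori]{Gaussian contractions onto flat tori and stability of lattices}
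\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the least Lipschitz constant of a map that carries Gaussian measure to the uniform measure on a flat torus. The constant is the largest value of $\vol(T')^{1/\dim T'}$ over the quotient tori $T'$. In particular, a lattice of determinant one is stable exactly when its torus is a contraction of the measure $e^{-\pi|x|^2}dx$. This is a form of the reverse Minkowski theorem in which no constant is lost. The map is obtained from a heat flow whose covariance solves a matrix differential equation governed by the theta function of the lattice. As applications we extend the waist inequality for rectangular tori to all flat tori with the same constant, and we compute the logarithmic Sobolev constant of every flat torus to within a factor $e^2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
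\label{s:intro}

The subject of this paper is the analytic meaning of stability for Euclidean lattices. A lattice is \emph{weakly stable} if all of its sublattices have determinant at least one, and it is \emph{stable} if in addition its own determinant equals one. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD2}, which was conjectured by Dadush (see \cite{DadushRegev}), says that weak stability can be detected by a Gaussian sum, up to a dilation that is logarithmic in the rank. Recently Letwin, Reis and Rothvoss \cite{LRR} characterized the duals of weakly stable lattices by the existence of certain strongly log-concave densities, up to a dilation by a universal constant. The problem treated here is to find a Gaussian criterion for stability that involves no dilation at all.

Let $L\subseteq\RR^n$ be a lattice of rank $n$, let $L^*$ be its dual, and let $m$ be the Haar probability measure on the flat torus $\TT_L=\RR^n/L$. Write $\gamma_n$ for the probability measure $e^{-\pi|x|^2}dx$ on $\RR^n$, and set
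\[
  \sigma(L)=\max_{0\neq N\subseteq L^*}(\det N)^{-1/\rk N},
\]
so that $L^*$ is weakly stable precisely when $\sigma(L)\le1$. We prove two theorems.
\begin{enumerate}
\item[(a)] The least Lipschitz constant of a map $\RR^n\to\TT_L$ that pushes $\gamma_n$ forward to $m$ is equal to $\sigma(L)$. See Theorem \ref{t:main}.
\item[(b)] If $a_1\le\dots\le a_n$ are the multiplicative slopes of the canonical filtration of $L$, then every continuous map $\TT_L\to\RR^{n-d}$ has a fibre of $d$-dimensional Minkowski content at least $a_1\cdots a_d$. See Theorem \ref{t:waist}.
\end{enumerate}
For $L=\ZZ^n$ the map in (a) is the Gaussian distribution function, applied in each coordinate. This is the map that Klartag \cite{Klartag} used to transfer Gromov's waist theorem \cite{Gromov} to the cube. Akopyan, Hubard and Karasev \cite{AHK} proved (b) for lattices with an orthogonal basis, where the $a_i$ are the lengths of the basis vectors. Our results say that orthogonality plays no role in either statement: every stable lattice behaves at least as well as $\ZZ^n$.

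Here is an outline of the construction. Following Kim and Milman \cite{KimMilman}, we move mass along the heat flow, starting from a periodized Gaussian and ending at the uniform measure. An inequality from \cite{RSD1} shows that the logarithm of the heat kernel is most concave at the origin. This controls the expansion of the flow, but only in the metric that defines the Laplacian at that moment. To avoid any loss we let the metric evolve together with the heat kernel. This leads in Section \ref{s:flow} to a boundary value problem for a pair of matrices. Stability enters once, through the estimate for theta functions in Section \ref{s:stability}. That estimate contains an uncontrolled constant, which turns out to be harmless. In Section \ref{s:bvp} we use it to solve the boundary value problem by a monotone iteration. Sections \ref{s:lipschitz}, \ref{s:waist} and \ref{s:applications} draw the conclusions. No form of the reverse Minkowski theorem or of the slicing theorem is used.

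We should say what is \emph{not} proved. Regev and Stephens-Davidowitz \cite{RSD2} ask whether $\ZZ^n$ has the largest theta function among stable lattices at every scale. The analogous statement is known for Epstein zeta functions \cite{ERSD}, and the inequality itself is known for integral unimodular lattices of rank at most $32$ \cite{Kominers}. Our results fall short of answering this question. Although (a) is sharp for every lattice, the bound on theta functions that follows from it (Corollary \ref{c:counting}) is not. Also, the measures that we construct on $\RR^n$ are not claimed to be log-concave, so that (a) does not contain the existence theorem of \cite{LRR}.

\section{Theta functions and heat kernels}
\label{s:theta}

Inequalities between symmetric matrices are meant in the sense of quadratic forms. The determinant of a lattice is its covolume in its linear span, and the zero lattice has determinant one. Only finitely many sublattices of a given lattice have determinant below a given bound, and so the maximum defining $\sigma(L)$ exists. Note that $\sigma(cL)=c\,\sigma(L)$ for $c>0$.

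Let $E\subseteq\RR^n$ be a subspace and let $\pi_E$ be the orthogonal projection onto it. Then $L^*\cap E$ spans $E$ if and only if $L\cap E^\perp$ spans $E^\perp$. In that case $\pi_EL$ is the dual of $L^*\cap E$ inside $E$, and the quotient torus $E/\pi_EL$ has volume
\begin{equation}
\label{eq:quotient}
  \det(\pi_EL)=\frac{\det L}{\det(L\cap E^\perp)}=\frac1{\det(L^*\cap E)}.
\end{equation}
Thus $\sigma(L)$ is the largest value of $\vol(T')^{1/\dim T'}$ over these quotient tori $T'$. Equation \eqref{eq:quotient} also shows that a lattice $L$ of determinant one is stable if and only if $\sigma(L)=1$.

\begin{dfn}
For a positive definite matrix $C$, the \emph{heat kernel} on $\TT_L$ with parameter $C$ is
\[
  u_C(x)=\sum_{\xi\in L^*}e^{-\pi\ip{C\xi}{\xi}}e^{2\pi i\ip{\xi}{x}}.
\]
We also set
\[
  Z(C)=u_C(0),\qquad
  K(C)=\frac{2\pi}{Z(C)}\sum_{\xi\in L^*}e^{-\pi\ip{C\xi}{\xi}}\,\xi\xi^t .
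\]
\end{dfn}

By Poisson summation,
\begin{equation}
\label{eq:poisson}
  u_C(x)=\frac{\det L}{\sqrt{\det C}}\sum_{\ell\in L}e^{-\pi\ip{C^{-1}(x+\ell)}{x+\ell}}.
\end{equation}
Hence $u_C>0$, and $u_C\,m$ is the image of $\gamma_n$ under the map $x\mapsto C^{1/2}x \bmod L$. From the Fourier series we read off that
\begin{equation}
\label{eq:basic}
  |u_C(x)-1|\le Z(C)-1,\qquad \nabla u_C(0)=0,\qquad \nabla^2\log u_C(0)=-2\pi K(C).
\end{equation}
If $C=C(s)$ is a $C^1$ path, then
\begin{equation}
\label{eq:heat}
  \partial_su_C=\frac1{4\pi}\Tr\left(C'\,\nabla^2u_C\right),\qquad
  \frac{d}{ds}\,2\log Z(C)=-\Tr\left(K(C)C'\right).
\end{equation}
Finally, $\log Z$ is a convex function of $C$, by H\"older's inequality.

The next lemma is due to Regev and Stephens-Davidowitz \cite{RSD1}. It comes from Riemann's formula for the tensor square of a theta function. We recall the short proof.

\begin{lem}
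\label{l:hessian}
The following properties hold:
\begin{enumerate}
\item $\nabla^2\log u_C(x)\ge-2\pi K(C)$ for all $x\in\RR^n$;
\item if $0<C\le D$, then $K(D)\le K(C)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $q(x)=\ip{C^{-1}x}{x}$ and $\rho(x)=\sum_{\ell\in L}e^{-\pi q(x+\ell)}$, which is a constant multiple of $u_C$. Let $\Theta(z)$ be the vector indexed by $c\in L/2L$ with coordinates
\[
  \Theta_c(z)=\sum_{\ell\in c}e^{-\pi q(z+\ell)/2}.
\]
The map $(\ell,\ell')\mapsto(\ell+\ell',\ell-\ell')$ identifies $L^2$ with the set of pairs that are congruent modulo $2L$. The parallelogram law therefore gives
\[
  \rho(x)\rho(y)=\ip{\Theta(x+y)}{\Theta(x-y)}.
\]
Taking $y=0$ shows that $|\Theta(z)|^2=\rho(z)\rho(0)$. By the Cauchy--Schwarz inequality,
\[
  \rho(x)^2\rho(y)^2\le\rho(0)^2\rho(x+y)\rho(x-y).
\]
Take logarithms and compare the terms of order two in $y$. The result is $\nabla^2\log\rho(0)\le\nabla^2\log\rho(x)$, which is (1).

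For (2), let $C(s)$ be the segment from $C$ to $D$, so that $C'\ge0$, and write $h=\log u_{C(s)}$. By \eqref{eq:heat} and part (1),
\[
  4\pi\,\partial_sh(x)=\Tr(C'\nabla^2h(x))+\ip{C'\nabla h(x)}{\nabla h(x)}
  \ge\Tr(C'\nabla^2h(0))=4\pi\,\partial_sh(0).
\]
So $h(x)-h(0)$ is nondecreasing in $s$. This function and its gradient vanish at $x=0$. Hence its Hessian at $x=0$, namely $-2\pi K(C(s))$, is nondecreasing as well.
\end{proof}

\begin{ex}
\label{ex:cube}
If $L=\ZZ$, then $\Phi(x)=\int_0^xe^{-\pi t^2}dt$ carries $\gamma_1$ to Lebesgue measure on $(-\frac12,\frac12)$, and its Lipschitz constant is $\Phi'(0)=1=\sigma(\ZZ)$. For a general lattice one can apply multiples of $\Phi$ along the Gram--Schmidt directions of a basis. The Lipschitz constant is then the greatest Gram--Schmidt length, which is at least the length of a shortest vector of $L$. For the $E_8$ lattice, say, this construction gives at best $\sqrt2$, whereas $\sigma(E_8)=1$.
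\end{ex}

\section{Transport along the heat flow}
\label{s:flow}

Fix $S>0$. We look for $C^1$ paths of positive definite matrices $C(s)$ and $M(s)$, for $0\le s\le S$, such that
\begin{equation}
\label{eq:bvp}
  C'=M^{-1},\qquad M'=-K(C),\qquad C(0)=M(0)^{-1},\qquad M(S)=I.
\end{equation}
The matrix $M(s)$ is the metric used at time $s$. The first equation says that the heat kernel evolves by the Laplacian of this metric. The second says that the metric shrinks just fast enough to cancel the expansion of the flow at the origin.

\begin{prop}
\label{p:flow}
Suppose that $(C,M)$ solves \eqref{eq:bvp}. Then there is an odd $1$-Lipschitz map $\Phi\colon\RR^n\to\RR^n$ whose reduction modulo $L$ pushes $\gamma_n$ forward to $u_{C(S)}\,m$.
\end{prop}
\begin{proof}
Write $u_s=u_{C(s)}$, and consider the vector field
\[
  v_s=-\frac1{4\pi}M(s)^{-1}\nabla\log u_s .
\]
It is smooth, odd and $L$-periodic in $x$, and it and its $x$-derivatives are continuous in $(s,x)$. So it generates a flow $\varphi_s$ of odd diffeomorphisms of $\RR^n$ that descend to $\TT_L$. Since $C'=M^{-1}$, equation \eqref{eq:heat} reads $\partial_su_s+\operatorname{div}(u_sv_s)=0$. Therefore $u_s(\varphi_s(x))\det D\varphi_s(x)$ does not depend on $s$. In other words, $\varphi_s$ pushes $u_0\,m$ forward to $u_s\,m$.

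Fix $x,\eta_0\in\RR^n$ and put $\eta=D\varphi_s(x)\eta_0$. If $H$ denotes the Hessian of $\log u_s$ at $\varphi_s(x)$, then $\eta'=-\frac1{4\pi}M^{-1}H\eta$. By part (1) of Lemma \ref{l:hessian},
\[
  \frac d{ds}\ip{M\eta}{\eta}=-\ip{K(C)\eta}{\eta}-\frac1{2\pi}\ip{H\eta}{\eta}\le0 .
\]
The boundary conditions in \eqref{eq:bvp} now give $|D\varphi_S(x)\eta_0|^2\le\ip{C(0)^{-1}\eta_0}{\eta_0}$. Thus $\Phi(x)=\varphi_S(C(0)^{1/2}x)$ is $1$-Lipschitz, and it has the required image measure by \eqref{eq:poisson}.
\end{proof}

\begin{rmk}
With a fixed metric, the flow above is that of Kim and Milman \cite{KimMilman}. Heat flows with a time-dependent covariance occur in the multiscale Bakry--\'Emery criterion of Bauerschmidt and Bodineau \cite{BB}, and Shenfeld \cite{Shenfeld} used them to build Lipschitz transport maps. What is needed here is the particular choice \eqref{eq:bvp}, together with a proof that stability makes it solvable.
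\end{rmk}

\section{Stability and the growth of theta functions}
\label{s:stability}

In this section and the next we assume that $\sigma=\sigma(L)<1$, and we fix a number $\theta$ with $\sigma^2<\theta<1$.

\begin{lem}
\label{l:growth}
There is a constant $A\ge0$, depending on $L$ and $\theta$, such that for all positive definite $C$,
\[
  Z(C)^2\le\det\left(I+\theta C^{-1}+A(I+C)^{-2}\right).
\]
\end{lem}
\begin{proof}
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $C$. Decreasing an eigenvalue increases $Z$. If we replace each $\lambda_i$ by $\min(1,\lambda_i)$ and apply \eqref{eq:poisson}, we obtain the rough bound
\begin{equation}
\label{eq:rough}
  Z(C)^2\le c_L\prod_{i=1}^n\max(1,\lambda_i^{-1}),\qquad
  c_L=\Bigl(\det L\sum_{\ell\in L}e^{-\pi|\ell|^2}\Bigr)^2 .
\end{equation}

Suppose that the lemma is false. Then for every $j\ge1$ there is a matrix $C_j$, with eigenvalues $\lambda_{1j}\le\dots\le\lambda_{nj}$, such that
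\begin{equation}
\label{eq:false}
  Z(C_j)^2>\prod_{i=1}^n\Bigl(1+\frac\theta{\lambda_{ij}}+\frac j{(1+\lambda_{ij})^2}\Bigr).
\end{equation}
Pass to a subsequence along which each $\lambda_{ij}$ converges in $[0,\infty]$ and an orthonormal basis of eigenvectors converges. The $i$th factor in \eqref{eq:false} is at least $\theta\max(1,\lambda_{ij}^{-1})$. If $\lambda_{ij}$ had a finite nonzero limit, then the quotient of this factor by $\max(1,\lambda_{ij}^{-1})$ would tend to infinity, contrary to \eqref{eq:rough}. So for some $k$ the first $k$ eigenvalues tend to $0$, and the others tend to $\infty$.

If $k=0$, then $Z(C_j)^2-1\le Z(\lambda_{1j}I)^2-1$ is exponentially small in $\lambda_{1j}$. But \eqref{eq:false} says that it exceeds $\theta/\lambda_{1j}$, a contradiction.

Now let $k\ge1$, and set $z_j=Z(C_j)\prod_{i\le k}\lambda_{ij}^{1/2}$. By \eqref{eq:false} we have $z_j^2>\theta^k$. It therefore suffices to prove that
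\begin{equation}
\label{eq:limsup}
  \limsup_jz_j\le\sigma^k .
\end{equation}
Let $P_j$ be the orthogonal projection onto the span of the first $k$ eigenvectors, so that $P_j\to\pi_E$ for some subspace $E$ of dimension $k$. Fix $a,R>0$. For large $j$ the first $k$ eigenvalues are at most $1/a$, and the others are at least $R$. Replace the latter by $R$ and apply \eqref{eq:poisson}. This gives
\[
  z_j\le\frac{\det L}{R^{(n-k)/2}}\sum_{\ell\in L}
  \exp\Bigl(-\pi a|P_j\ell|^2-\frac\pi R|\ell-P_j\ell|^2\Bigr).
\]
Let $j\to\infty$, and then let $a\to\infty$. By dominated convergence,
\[
  \limsup_jz_j\le\frac{\det L}{R^{(n-k)/2}}\sum_{\ell\in L\cap E^\perp}e^{-\pi|\ell|^2/R}.
\]
Finally let $R\to\infty$. If $L\cap E^\perp$ has rank less than $n-k$, then the right side tends to zero. Otherwise it tends to $\det L/\det(L\cap E^\perp)$. By \eqref{eq:quotient} this equals $1/\det(L^*\cap E)$, which is at most $\sigma^k$. This proves \eqref{eq:limsup}.
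\end{proof}

The matrix in Lemma \ref{l:growth} is the gradient of the function
\[
  W(C)=\Tr C+\theta\log\det C-A\Tr\left((I+C)^{-1}\right).
\]
If $X$ and $Y$ are positive definite, then $\Tr(XY)\ge n\det(XY)^{1/n}$. So along any $C^1$ path with $C>0$ and $C'>0$ we have
\begin{equation}
\label{eq:calibration}
  \frac d{ds}W(C)\ \ge\ n\left(Z(C)^2\det C'\right)^{1/n}\ \ge\ n+2\log Z(C)+\log\det C',
\end{equation}
where the second step is the inequality $t\ge1+\log t$. The constant $A$ contributes only a bounded term to $W$:
\begin{equation}
\label{eq:Wbounds}
  -nA\le W(C)-\Tr C-\theta\log\det C\le0 .
\end{equation}
This is the reason that its size will not matter.

\section{The boundary value problem}
\label{s:bvp}

We keep the hypothesis $\sigma(L)<1$ and the constants $\theta$ and $A$ of Section \ref{s:stability}. Call $C\colon[0,S]\to\RR^{n\times n}$ an \emph{increasing path} if it is symmetric and of class $C^1$, with $C(0)>0$ and $C'>0$. For such a path define
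\[
  M_C(s)=I+\int_s^SK(C(t))\,dt,\qquad
  (\cR C)(s)=M_C(0)^{-1}+\int_0^sM_C(t)^{-1}\,dt .
\]
Then $\cR C$ is again an increasing path, and $(C,M_C)$ solves \eqref{eq:bvp} if $\cR C=C$. Since $M_C\ge I$, we always have
\begin{equation}
\label{eq:upper}
  (\cR C)(s)\le(1+s)I .
\end{equation}
Both $K$ and matrix inversion reverse the order. Hence $C\le D$ on $[0,S]$ implies that $\cR C\le\cR D$ on $[0,S]$.

To keep the iterates of $\cR$ from degenerating we use a Lyapunov function. Put $\psi(X)=\log\det X-\Tr X+n$, and define
\[
  \cA(C)=\psi(C(0))+\int_0^S\bigl(\psi(C')+2\log Z(C)\bigr)\,ds .
\]

\begin{lem}
\label{l:action}
Let $C$ be an increasing path. Then the following hold:
\begin{enumerate}
\item $\cA(\cR C)\ge\cA(C)$;
\item if $C(S)\le(1+S)I$, then
\[
  \cA(C)\le(1-\theta)\log\det C(0)+n\bigl(1+A+\log(1+S)\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the standard device of replacing the convex part of a functional by its tangent. Write $M=M_C$ and $D=\cR C$. By \eqref{eq:heat} and the convexity of $\log Z$,
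\[
  2\log Z(D)-2\log Z(C)\ge-\Tr\bigl(K(C)(D-C)\bigr).
\]
For any $C^1$ path $X$, integration by parts gives
\[
  \int_0^S\Tr(K(C)X)\,ds=\Tr\bigl((M(0)-I)X(0)\bigr)+\int_0^S\Tr\bigl((M-I)X'\bigr)\,ds .
\]
It follows that $\cA(D)-\cA(C)\ge\cB(D)-\cB(C)$, where
\[
  \cB(X)=\log\det X(0)-\Tr(M(0)X(0))+\int_0^S\bigl(\log\det X'-\Tr(MX')\bigr)\,ds .
\]
For $P>0$, the function $Y\mapsto\log\det Y-\Tr(PY)$ on positive definite matrices is largest at $Y=P^{-1}$. Since $D(0)=M(0)^{-1}$ and $D'=M^{-1}$, we get $\cB(D)\ge\cB(C)$.

For (2), integrate \eqref{eq:calibration} to obtain
\[
  \cA(C)\le\log\det C(0)+n-\Tr C(S)+W(C(S))-W(C(0)).
\]
By \eqref{eq:Wbounds} we have $W(C(S))-\Tr C(S)\le n\log(1+S)$, and also $-W(C(0))\le nA-\theta\log\det C(0)$. The claim follows.
\end{proof}

\begin{prop}
\label{p:bvp}
Suppose that $\sigma(L)<1$. For every $S>0$ there is a solution $(C^S,M^S)$ of \eqref{eq:bvp}, and these solutions can be chosen so that $Z(C^S(S))\to1$ as $S\to\infty$.
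\end{prop}
\begin{proof}
Let $C_0(s)=(1+s)I$ and $C_{j+1}=\cR C_j$. By \eqref{eq:upper} we have $C_1\le C_0$, and so the whole sequence $C_j$ is decreasing. Since $\psi(I)=0$ and $Z\ge1$, we have $\cA(C_0)\ge0$. Part (1) of Lemma \ref{l:action} gives $\cA(C_j)\ge0$ for all $j$, and then part (2) gives
\begin{equation}
\label{eq:b}
  -\log\det C_j(0)\le b,\qquad\text{where}\quad b=\frac{n(1+A+\log(1+S))}{1-\theta}.
\end{equation}
As $C_j(0)\le I$, this implies that $C_j(s)\ge C_j(0)\ge e^{-b}I$. Hence the $C_j$ converge pointwise to some $C\ge e^{-b}I$, and the matrices $K(C_j(s))$ are uniformly bounded. By dominated convergence, $C$ satisfies the integral equation $C=\cR C$. This equation shows that $C$ is an increasing path. So $C$ and $M=M_C$ solve \eqref{eq:bvp}.

It remains to estimate $z=Z(C(S))$. By \eqref{eq:bvp} and \eqref{eq:heat},
\[
  \frac d{ds}\log\det M=-\Tr(M^{-1}K(C))=\frac d{ds}\,2\log Z(C).
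\]
Thus $Z(C)^2\det C'=Z(C)^2/\det M$ is constant, and its value at $s=S$ is $z^2$. Integrate the first inequality in \eqref{eq:calibration}, and use \eqref{eq:Wbounds}, \eqref{eq:upper} and \eqref{eq:b}:
\[
  nSz^{2/n}\le W(C(S))-W(C(0))\le n(1+S)+n\log(1+S)+b+nA .
\]
Since $b=O(\log S)$, we conclude that $1\le z^{2/n}\le1+O(S^{-1}\log S)$.
\end{proof}

\section{The optimal Lipschitz constant}
\label{s:lipschitz}

For the lower bound, and again in Section \ref{s:waist}, we need the Gaussian waist theorem. We write $Y_r$ for the open $r$-neighbourhood of a set $Y$, $B^k_r$ for the ball of radius $r$ about the origin in $\RR^k$, and $\omega_k$ for the volume of $B_1^k$.

\begin{thm}[Gromov \cite{Gromov}; see also \cite{Klartag}]
\label{t:gromov}
Let $1\le k\le p$ and let $f\colon\RR^p\to\RR^k$ be continuous. Then there is a point $y\in\RR^k$ such that $\gamma_p(f^{-1}(y)_r)\ge\gamma_k(B_r^k)$ for all $r>0$.
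\end{thm}

\begin{thm}
\label{t:main}
Let $L\subseteq\RR^n$ be a lattice of rank $n$. Then the following hold:
\begin{enumerate}
\item there is an odd $\sigma(L)$-Lipschitz map $\Phi\colon\RR^n\to\TT_L$ with $\Phi_*\gamma_n=m$;
\item if $p\ge1$ and $\Phi\colon\RR^p\to\TT_L$ is a $\lambda$-Lipschitz map with $\Phi_*\gamma_p=m$, then $\lambda\ge\sigma(L)$.
\end{enumerate}
In particular, $L^*$ is weakly stable if and only if $m$ is the image of $\gamma_n$ under a $1$-Lipschitz map.
\end{thm}
\begin{proof}
First suppose that $\sigma(L)<1$. Propositions \ref{p:bvp} and \ref{p:flow} provide odd $1$-Lipschitz maps $\Phi_S\colon\RR^n\to\RR^n$ whose reductions push $\gamma_n$ forward to $u_{C^S(S)}\,m$. These densities tend to $1$ uniformly, by \eqref{eq:basic}. Since $\Phi_S(0)=0$, the Arzel\`a--Ascoli theorem gives a sequence $S\to\infty$ along which $\Phi_S$ converges locally uniformly to an odd $1$-Lipschitz map $\Phi$. For continuous $g$ on $\TT_L$, dominated convergence yields
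\[
  \int g\circ\Phi\,d\gamma_n=\lim\int g\circ\Phi_S\,d\gamma_n=\int g\,dm .
\]

For general $L$, let $c>\sigma(L)$ and apply this to $c^{-1}L$. After rescaling we get an odd $c$-Lipschitz map $\RR^n\to\RR^n$ whose reduction modulo $L$ pushes $\gamma_n$ forward to $m$. Let $c$ decrease to $\sigma(L)$ and pass to a limit as before. This proves (1).

For (2), we may assume that $p\ge n$ by adding variables on which $\Phi$ does not depend. Choose a quotient torus $T'=E/\pi_EL$ of dimension $k$ and volume $\sigma(L)^k$. Lift $\Phi$ to a $\lambda$-Lipschitz map $\RR^p\to\RR^n$, and let $f$ be the composition of this lift with $\pi_E$. The reduction of $f$ pushes $\gamma_p$ forward to the Haar probability measure of $T'$. Let $y$ be as in Theorem \ref{t:gromov}. Since $f$ maps $f^{-1}(y)_r$ into the ball of radius $\lambda r$ about $y$,
\[
  \gamma_k(B_r^k)\le\gamma_p(f^{-1}(y)_r)\le\frac{\omega_k(\lambda r)^k}{\sigma(L)^k}.
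\]
The left side is asymptotic to $\omega_kr^k$ as $r\to0$, and so $\lambda\ge\sigma(L)$.
\end{proof}

\section{Waists of flat tori}
\label{s:waist}

Recall from \cite{Stuhler} and \cite{Grayson} that every lattice has a \emph{canonical filtration}
\[
  0=L_0\subset L_1\subset\dots\subset L_h=L
\]
by primitive sublattices, with the following property. Let $E_j$ be the orthogonal complement of $L_{j-1}$ in the span of $L_j$. Then $\pi_{E_j}L_j$ is $\alpha_j$ times a stable lattice, where $0<\alpha_1<\dots<\alpha_h$. We list the numbers $\alpha_j$, each repeated $\dim E_j$ times, as $a_1\le\dots\le a_n$.

\begin{dfn}
The \emph{$d$-dimensional Minkowski content} of a closed set $Y\subseteq\TT_L$ is
\[
  \cM_d(Y)=\liminf_{r\to0}\frac{\vol(Y_r)}{\omega_{n-d}\,r^{n-d}}.
\]
\end{dfn}

For a compact smooth submanifold of dimension $d$ this is the usual volume. The next lemma is the device used in \cite{Klartag} and \cite{AHK} to pass from cubes to boxes. We give the proof in the periodic setting.

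\begin{lem}
\label{l:stretch}
Let $D$ be a positive definite matrix with eigenvalues $a_1\le\dots\le a_n$, and let $1\le d<n$. If $L'$ is a lattice of rank $n$ and $Y\subseteq\TT_{L'}$ is closed, then the set $DY\subseteq\TT_{DL'}$ satisfies
\[
  \cM_d(DY)\ge a_1\cdots a_d\,\cM_d(Y).
\]
\end{lem}
\begin{proof}
In an orthonormal eigenbasis write $D=a_dD_+D_-$, where
\[
  D_-=\diag\Bigl(\frac{a_1}{a_d},\dots,\frac{a_d}{a_d},1,\dots,1\Bigr),\qquad
  D_+=\diag\Bigl(1,\dots,1,\frac{a_{d+1}}{a_d},\dots,\frac{a_n}{a_d}\Bigr).
\]
The scalar $a_d$ multiplies $\cM_d$ by $a_d^d$. Since $D_-\le I$, we have $D_-(Y_r)\subseteq(D_-Y)_r$, and so $D_-$ multiplies $\cM_d$ by at least $\det D_-$. It remains to show that $D_+$ does not decrease the volume of $r$-neighbourhoods. For this we may assume that $D_+$ multiplies a single coordinate by some $t\ge1$.

Consider first a finite set $X\subseteq\RR^n$. A line in the direction of that coordinate meets $(D_+X)_r$ in a union of intervals $(tc_i-r_i,tc_i+r_i)$, where $c_i$ and $r_i$ do not depend on $t$. The length of the union is a continuous piecewise linear function of $t$. If a component of the union has endpoints $tc_i-r_i$ and $tc_j+r_j$, then $t(c_j-c_i)\ge|r_j-r_i|$, so that $c_j\ge c_i$. The length is therefore nondecreasing in $t$. By Fubini's theorem,
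\[
  \vol((D_+X)_r)\ge\vol(X_r).
\]
Exhausting a countable dense subset extends this inequality to all bounded sets $X$. Now let $P$ be a fundamental parallelotope of the lattice. Apply the inequality to the part of the inverse image of $Y$ that lies in $jP$, divide by $j^n$, and let the integer $j$ tend to infinity. This gives the same inequality on the torus.
\end{proof}

\begin{thm}
\label{t:waist}
Let $L\subseteq\RR^n$ be a lattice of rank $n$, and let $a_1\le\dots\le a_n$ be defined by its canonical filtration. If $1\le d<n$ and $f\colon\TT_L\to\RR^{n-d}$ is continuous, then there is a point $y$ with
\[
  \cM_d(f^{-1}(y))\ge a_1\cdots a_d .
\]
In particular, if $L$ is stable, then some fibre has content at least one.
\end{thm}
\begin{proof}
First let $L$ be stable, so that $\vol=m$ and $\sigma(L)=1$. Let $\Phi$ be the $1$-Lipschitz map from Theorem \ref{t:main}, and apply Theorem \ref{t:gromov} to $f\circ\Phi$. The map $\Phi$ sends $(f\circ\Phi)^{-1}(y)_r$ into $f^{-1}(y)_r$. Hence $\vol(f^{-1}(y)_r)\ge\gamma_{n-d}(B_r^{n-d})$ for all $r$, and $\cM_d(f^{-1}(y))\ge1$.

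In general let $D$ act on $E_j$ as the scalar $\alpha_j$, and put $L'=D^{-1}L$. Then $L'$ has a filtration whose graded pieces are stable. The determinant of a sublattice of $L'$ is the product of the determinants of the sublattices that it induces in these pieces. Therefore $L'$ is stable. Apply the first case to $f\circ D$ on $\TT_{L'}$, and then use Lemma \ref{l:stretch}.
\end{proof}

\begin{rmk}
Suppose that $d=\rk L_j$ for some $0<j<h$. Then $a_1\cdots a_d=\det L_j$ is the volume of the subtorus spanned by $L_j$. Divide by this subtorus, and apply the cosine to each angular coordinate of the quotient. Every fibre of the resulting map consists of at most $2^{n-d}$ translates of the subtorus. For such $d$, Theorem \ref{t:waist} is thus optimal up to a factor that depends only on the codimension.
\end{rmk}

\section{Functional inequalities and lattice points}
\label{s:applications}

Gaussian inequalities that are preserved by contractions can now be transferred to flat tori. We give two examples. The \emph{logarithmic Sobolev constant} $\varrho(L)$ is the largest number such that
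\[
  \varrho(L)\Ent_m(f^2)\le2\int|\nabla f|^2\,dm
\]
for all smooth real functions $f$ on $\TT_L$. Here $\Ent_m(g)=\int g\log g\,dm-\left(\int g\,dm\right)\log\int g\,dm$.

\begin{cor}
\label{c:lsi}
Every lattice $L$ satisfies $2\pi\le\varrho(L)\,\sigma(L)^2\le2\pi e^2$.
\end{cor}
\begin{proof}
In our normalization, Gross's inequality \cite{Gross} says that
\[
  2\pi\Ent_{\gamma_n}(g^2)\le2\int|\nabla g|^2\,d\gamma_n
\]
for Lipschitz functions $g$. Take $g=f\circ\Phi$, with $\Phi$ as in Theorem \ref{t:main}. Since $|\nabla g|\le\sigma(L)\,|\nabla f|\circ\Phi$ almost everywhere, the lower bound follows.

For the upper bound, write $\sigma=\sigma(L)$. Functions on a quotient torus pull back to $\TT_L$ with the same entropy and energy. So we may work on a quotient of dimension $k$ and volume $\sigma^k$. Let $u$ be its heat kernel with parameter $cI$. Keeping one term of \eqref{eq:poisson} inside the logarithm, we find that
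\[
  \Ent_m(u)\ge\int\log\left(\sigma^kc^{-k/2}e^{-\pi|x|^2}\right)d\gamma_k(x)=\frac k2\log\frac{\sigma^2}{ec}.
\]
By the Cauchy--Schwarz inequality, periodization does not increase Fisher information, and so $\int|\nabla u|^2u^{-1}\,dm\le2\pi k/c$. Now take $f=\sqrt u$ and $c=\sigma^2/e^2$.
\end{proof}

The second example uses E.~Milman's comparison of spectra under contractions \cite{Milman}. The idea of deducing a reverse Minkowski theorem from a comparison of eigenvalues appears in \cite{LRR}. Theorem \ref{t:main} supplies the following explicit form.

\begin{cor}
\label{c:counting}
Let $\Lambda$ be a weakly stable lattice of rank $n$. Then for all $r,t>0$,
\[
  \#\{\xi\in\Lambda:|\xi|\le r\}\le\binom{n+\lfloor2\pi r^2\rfloor}{n},\qquad
  \sum_{\xi\in\Lambda}e^{-\pi t|\xi|^2}\le\bigl(1-e^{-t/2}\bigr)^{-n}.
\]
\end{cor}
\begin{proof}
Put $L=\Lambda^*$, and let $\Phi$ be as in Theorem \ref{t:main}. The map $f\mapsto f\circ\Phi$ is an isometric embedding of $L^2(m)$ into $L^2(\gamma_n)$, and it does not increase the Dirichlet energy of smooth functions. The eigenvalues of the Dirichlet form on $\TT_L$ are $4\pi^2|\xi|^2$ for $\xi\in\Lambda$. Those for $\gamma_n$ are $2\pi(j_1+\dots+j_n)$ for $j\in\ZZ_{\ge0}^n$. By the min-max principle, the $i$th eigenvalue on the torus is at least the $i$th Gaussian eigenvalue, for every $i$. Both inequalities follow.
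\end{proof}

\end{document}
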